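\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\cal O}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gc}{{\mathfrak c}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\begin{document}

\begin{center}
\Large\bf Birational superrigidity of general\\
Fano complete intersections of index one
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
A general Fano complete intersection of index one and dimension $M\geq 4$ in
projective space is shown to be birationally superrigid, whatever its
multidegree. This includes the series $2\cdots2$, $2\cdots2\cdot3$,
$2\cdots2\cdot4$ and all the families of small dimension. The bound $M\geq4$
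is optimal.

Bibliography: 21 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Statement of the main result.} Fix integers $2\leq d_1\leq\dots\leq
d_k$ and put $M=\sum(d_i-1)$, $d=\prod d_i$. A smooth complete intersection
$$
V=\{f_1=\dots=f_k=0\}\subset\PP^{M+k},\qquad \deg f_i=d_i,
$$
over $\CC$ is said to be of type $d_1\cdots d_k$; exponents denote repeated
degrees. It has dimension $M$ and degree $d$. For $M\geq3$ its Picard group is
generated by the hyperplane class $H=-K_V$. The variety $V$ is {\it
birationally superrigid} if the pair $(V,\frac1n\Sigma)$ is canonical for
every mobile linear system $\Sigma\subset|nH|$.

{\bf Theorem 1.} {\it For every type with $M\geq4$, a Zariski general complete
intersection $V$ of that type is birationally superrigid. In particular,

{\rm (i)} $V$ has no dominant rational map to a variety of positive dimension
with fibres of negative Kodaira dimension, and so $V$ is not rational;

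{\rm (ii)} every birational map from $V$ to the total space of a Mori fibre
space is an isomorphism;

{\rm (iii)} $\mathop{\rm Bir}V=\mathop{\rm Aut}V$.}

For the deduction of (i)--(iii) see \cite[Chapter 2]{Book}. Pukhlikov
\cite{P13} obtained superrigidity for the types $2^{k_1}\cdot3^{k_2}$ with
$k_2\geq2$, $M\geq12$, and for five types with $M=10,11$. Theorem 1 removes
both restrictions. It proves, for the ordinary projective space, the part of
\cite[Conjecture 1]{P14} that concerns general varieties. The statement is
false for $M=3$: a general $V_{2\cdot3}$ has non-regular birational
involutions, and $V_{2\cdot2\cdot2}$ is birational to a conic bundle. The same
conjecture predicts superrigidity of {\it every} smooth $V$ with $M\geq5$. We
do not prove that.

{\bf 0.2. The regularity conditions.} In affine coordinates centred at a point
$o\in V$, write $f_i=q_{i,1}+\dots+q_{i,d_i}$ with $q_{i,j}$ homogeneous of
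degree $j$. Restrict the $q_{i,j}$ with $j\geq2$ to
$E=\PP(T_oV)\cong\PP^{M-1}$, and order them by $j$ and then by $i$. We get
forms $p_1,\dots,p_M$ of degrees $\delta_1\leq\dots\leq\delta_M$. The ideals
$(p_1,\dots,p_s)$ do not depend on the affine chart. The common zeros of all
the $p_s$ are the directions of the lines on $V$ through $o$.

(R1) For every $o\in V$ the scheme $\{p_1=\dots=p_{M-1}=0\}$ is finite.

For the type $2^M$ let $\Delta_o$ be the scheme $\{p_1=\dots=p_M=0\}$. For the
other types let $\Delta_o$ be the union of those connected components of the
scheme in (R1) that are supported on $\{p_M=0\}$. Put
$$
\lambda(o)=\sum_{p\in\Delta_o}e(I_p),
$$
where $I_p\subset\OO_{E,p}$ is the ideal of $\Delta_o$ and $e$ is the Samuel
multiplicity. A finite scheme is {\it curvilinear} if its tangent spaces have
dimension at most one. A scheme of length $l$ is {\it linearly independent} if
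it spans a $\PP^{l-1}$.

(R2) If $\Delta_o$ is curvilinear, it is linearly independent; hence
$\lambda(o)\leq M$. If it is not curvilinear, then
$\lambda(o)\leq3\cdot2^{M/2-2}$, and for the type $2^7$ moreover
$\lambda(o)=4$. The points $o$ with non-curvilinear $\Delta_o$ form a set of
codimension at least 5 in $V$, and at least 7 for the type $2^M$. The points
with $\lambda(o)\geq4$ form a set of codimension at least 4.

The other conditions concern small dimensions only. Fix $N_0\geq d$, depending
only on the type. For $M=4$ take $N_0$ so large that, under (R1), every
irreducible curve in the variety of lines of $V$ whose members meet a fixed
curve of degree $<8$ has Pl\"ucker degree at most $N_0$. This is possible,
since the lines on $V$ meeting such a curve form a set of dimension at most
one, defined by equations of bounded degree.

(R3) For $M=4,6$: if a subvariety of $V$ of dimension $M/2$ has degree at most
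$N_0$, this degree is divisible by $d$.

(R4) For $M=4,5$: every line $\ell\subset V$ has $H^1(N_{\ell/V})=0$. If $C$
is the normalization of an irreducible curve of degree at most $N_0$ in the
variety of lines, and $\sigma$ is the Pl\"ucker class, then
$|K_C-d_k\sigma|\neq\emptyset$.

(R5) For the type $2^5$: linear sections of $V$ of codimension two have
multiplicity at most 4 at every point.

We call $V$ {\it regular} if it satisfies (R1)--(R5). Theorem 1 is the
combination of the next two statements.

{\bf Theorem 2.} {\it For $M\geq4$, the tuples $(f_1,\dots,f_k)$ defining a
regular variety contain a non-empty Zariski open set.}

{\bf Theorem 3.} {\it A regular complete intersection of dimension $M\geq4$ is
birationally superrigid.}

{\bf 0.3. Plan of the paper and earlier work.} Theorem 3 is proved in \S1,
using a local inequality (\S2) and multiplicity estimates (\S3). Theorem 2 is
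proved in \S4.

The classical method intersects a component $X$ of the self-intersection of a
mobile system with hypertangent divisors. When almost all the equations are
quadratic, the lines on $V$ spoil the resulting estimate. We first intersect
$X$ with one more divisor $G$, obtained from Nadel vanishing. It has small
degree, does not contain $X$, and vanishes to high order along the maximal
singularity. The closer the multiplicity of $X$ is to the bound in the
$4n^2$-inequality, the larger the discrepancy of the singularity, and the more
we gain from $G$. This gain exceeds the loss caused by the lines. Separate
arguments are needed for the types $2^4$ and $2^5$, and for centres covered by
lines when $M=4,5$.

The subject begins with the theorem of Iskovskikh and Manin on the quartic
threefold \cite{IM}. General hypersurfaces of index one were treated by
Pukhlikov \cite{P98}, and all smooth ones by de Fernex \cite{dF}. For general
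complete intersections Pukhlikov proved superrigidity when $M\geq2k+1$
\cite{P01}, when $d_k\geq4$ and $M\geq\max(7,k+3)$ \cite{P14}, and in the
cases of \cite{P13} quoted above. The type $2\cdot4$ was studied by Cheltsov
\cite{Ch}. Evans and Pukhlikov \cite[Sec.~0.5]{EP} list the three series
$2^M$, $2^{M-2}\cdot3$, $2^{M-3}\cdot4$ and finitely many families with
$M\leq11$ as open. Suzuki \cite{Su} and Zhuang \cite{Zh} dispensed with
generality in small codimension; Zhuang's range is $M\geq10k$.

Several ideas are borrowed. Applying Nadel vanishing to a multiple of the
mobile system is due to de Fernex \cite{dF} and Zhuang \cite{Zh}. Cutting a
log canonical centre down to a point is familiar from \cite{AS}. The
degeneration to monomial ideals in \S2 follows de Fernex, Ein and Musta\c
t\u a \cite{dFEM}. Hypertangent divisors are Pukhlikov's. From \cite{P13} we
take the separate treatment of lines, and the idea of bounding their
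multiplicities by specializing one equation to a reducible one. Condition (R4)
is verified by the method of Ein and Voisin \cite{Ein,Vo}.

\section*{\S1. Proof of birational superrigidity}

{\bf 1.1. Start of the proof.} Suppose that $V$ is regular but not superrigid.
Then there are a mobile system $\Sigma\subset|nH|$ and a prime divisor $F$
over $V$, of log discrepancy $A$, with
$$
\ord_F\Sigma>n(A-1).
$$
We may assume that $\Sigma$ is a pencil. Let $\gb$ be its base ideal, $Z$ the
intersection cycle of two of its members, and $B$ the centre of $F$. Thus
$\deg Z=n^2d$.

For a subvariety $X$ of codimension two we always write $\deg X=md$. For
$M\geq5$ the number $m$ is an integer by the Lefschetz theorem. For $M=4$ we
have $m\geq1$ by (R3). Since $\mult_B\Sigma>n$, the case $\codim B=2$ would
give $\deg Z>n^2d$. Hence $\codim B\geq3$.

We now state the two facts proved in \S\S2--3. Let $o$ be a smooth point of a
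threefold, and $v$ a divisorial valuation with centre $o$. Scale $v$ so that
$v(\gm_o)=1$, and let $u\geq3$ be its log discrepancy, scaled accordingly. Put
$\ga_N=\{g: v(g)\geq N\}$. For an effective 1-cycle $C$ and an ideal $\ga$,
let $e(\ga,C)$ be the sum of the orders of $\ga$ on the branches of $C$ at
$o$, counted with multiplicities. By subadditivity the limit
$$
\mu_v(C)=\lim_{N\to\infty}e(\ga_N,C)/N
$$
exists, and it is additive in $C$. From $\ga^r\subset\ga_{rv(\ga)}$ we get
\begin{equation}\label{mu}
e(\ga,C)\geq v(\ga)\mu_v(C),\qquad\mbox{in particular}\quad
\mult_oC\geq\mu_v(C).
\end{equation}

{\bf Proposition 1.1.} {\it Let $C=D_1\cdot D_2$, where $D_1,D_2$ are
effective divisors on the threefold without common components and
$v(D_i)\geq\rho>0$.

{\rm (i)} We have $\mu_v(C)\geq4\rho^2/(u-1)^2$.

{\rm (ii)} If $\rho>nu$, there is a smooth curve germ at $o$ such that the
multiplicities $\nu_0,\dots,\nu_3$ of $C$ at its successive infinitely near
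points $o,o_1,o_2,o_3$ satisfy}
$$
2\nu_0+\nu_1>16n^2\quad\mbox{\it or}\quad\nu_0+\nu_1+\nu_2+\nu_3>16n^2.
$$

Put $\Pi_c=\delta_{c+1}\cdots\delta_M$.

{\bf Proposition 1.2.} {\it Let $X\subset V$ be an irreducible subvariety of
codimension $c\in\{2,3\}$, and $o\in X$.

{\rm (i)} There is a number $\alpha\geq0$ with
\begin{equation}\label{hyp}
\mult_oX-\frac{\alpha}{\Pi_c}\leq\frac{2^c}{d}\deg X
\end{equation}
which satisfies the following bounds:

{\rm (a)} $\alpha\leq(\Pi_c/\delta_M)\mult_oX$;

{\rm (b)} $\alpha\leq\lambda(o)\max_\ell\mult_\ell X\leq\lambda(o)\mult_oX$,
where $\ell$ runs over the lines on $V$ through $o$;

{\rm (c)} $\alpha\leq(M-c)\mult_oX$ if $\Delta_o$ is curvilinear.

{\rm (ii)} Let $c=2$, $k\geq3$, and let the type be different from $2^4$. Then
the projection from the embedded tangent space of $V$ at $o$ is defined at a
general point of $X$, and the image of $X$ has dimension at least $k-3$.}

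{\bf 1.2. The auxiliary divisor.} Multiplier ideals are denoted by ${\cal J}$.
We use Nadel vanishing \cite[Sec.~9.4]{Laz} in the following form. If $\Theta$
is a non-negative rational combination of divisors and linear systems on $V$,
of total class $\theta H$ with $\theta<g+1$, then
$H^1(V,{\cal J}(\Theta)\otimes\OO(g))=0$.

{\bf Proposition 1.3.} {\it Let $X$ be a component of $Z$, let $t$ be the log
canonical threshold of $\frac1n\Sigma$ at the generic point of $X$, and let
$\tau$ be the integer part of $t$. Then $t\geq2\sqrt m$, and there is a
divisor
$$
G\in|(\tau+M-2)H|,\qquad X\not\subset G,
$$
whose equation lies in ${\cal J}(\gb^{(t-\eps)/n})$ for all small $\eps>0$. If
the type is not $2^4$ and a point $o\in X$ is given, the equation can be
chosen in}
$$
{\cal J}(\gb^{(t-\eps)/n}\gm_o^{K-\eps}),\qquad K=M-3+k-2(t-\tau).
$$

{\bf Proof.} An ideal of finite colength in the two-dimensional ring
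$\OO_{V,X}$ with log canonical threshold $c$ has multiplicity at least $4/c^2$
\cite[Theorem 0.1]{dFEM}. So $X$ has coefficient at least $4n^2/t^2$ in $Z$.
Comparing degrees gives $t^2\geq4m$.

Fix $o\in X$ and take a general point $x\in X$. By (R1), $X$ is not a cone, so
the projection from $o$ is an immersion on $X$ at $x$. Choose hyperplane
sections $L_1,\dots,L_{M-2}$ through $o$ and $x$ whose equations are local
coordinates on $X$ at $x$. Choose also a hyperplane section $L_0\ni o$ not
containing $x$. If $k\geq3$ and the type is not $2^4$, Proposition 1.2(ii)
allows us to take $L_0,L_1,\dots,L_{k-3}$ singular at $o$.

Take a log resolution of $\gb$ which is an isomorphism off the base locus.
Near $x$, all strata of its exceptional divisor are smooth over $X$. Hence the
exceptional divisor and the pull-backs of $L_1,\dots,L_{M-2}$ have normal
crossings near the fibre over $x$. Therefore
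$(V,\frac tn\Sigma+\sum_{i\geq1}L_i)$ is log canonical near $x$, and $x$ is a
log canonical centre. For rational $0<\eps_1\ll\eps_2\ll1$ put
$$
\Theta=(1-\eps_1)\Big(\frac tn\Sigma+\sum_{i\geq1}L_i\Big)
+(\tau+1-t-\eps_2)L_0+\eps_2|H-x|,
$$
where $|H-x|$ is the system of hyperplane sections through $x$. The pair
$(V,\Theta)$ is klt in a punctured neighbourhood of $x$ and is not klt at $x$.
The class of $\Theta$ is less than $(\tau+M-1)H$. By Nadel vanishing, some
section of $\OO(\tau+M-2)$ is non-zero at $x$ and lies in ${\cal J}(\Theta)$
away from $x$. Let $G$ be its divisor.

It remains to compute the multiplicity at $o$ of
$\sum_{i\geq1}L_i+(\tau+1-t)L_0$ for a type other than $2^4$. For $k\geq3$ it
is at least $(M-2)+(k-3)+2(\tau+1-t)=K$. For $k\leq2$ it is at least
$M-1-(t-\tau)\geq K$. The ideals in the statement are trivial at $x$ and do
not depend on small $\eps$. Q.E.D.

{\bf 1.3. Centres of codimension at least four.} Assume that $\codim B\geq4$.
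Let $o\in B$ be a general point, and $Y$ a general three-dimensional linear
section of $V$ through $o$. By inversion of adjunction \cite[Chapter 17]{Ko},
the pair $(Y,\frac1n\Sigma|_Y)$ is not log canonical at $o$. So there is a
valuation $v$ on $Y$, as in Sec.~1.1, with $v(\gb)>nu$.

In this subsection the type is neither $2^4$ nor $2^5$. We fix the divisors
$G$ for all components of $Z$ through $o$ before choosing $Y$. Put
$$
\varphi(u)=\frac{4u^2}{(u-1)^2}.
$$
By Proposition 1.1(i), some component $X$ of $Z$ satisfies
\begin{equation}\label{first}
\mult_oX\geq\mu_v(X\cdot Y)>m\varphi(u).
\end{equation}

Let $W\to V$ be a log resolution of $\gb\gm_o$, with $\gm_o\OO_W=\OO_W(-P)$.
The strict transform $Y_W$ of $Y$ is cut out by $M-3$ general members of a
free subsystem of $|H-P|$. So it is a log resolution of $\gb\gm_o|_Y$, and
$K_{Y_W/Y}=(K_{W/V}-(M-3)P)|_{Y_W}$. Restricting the condition of Proposition
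1.3 to $Y_W$, we obtain
$$
v(G)>\frac{t-\eps}{n}v(\gb)+(K-\eps-M+3)-u.
$$
Hence $v(G)\geq(t-1)u+k-2(t-\tau)$. By (\ref{mu}),
$\mult_o(X\cdot G)>m\varphi(u)v(G)$.

Let $\kappa$ be a number such that $\mult_oX'\leq\kappa\deg X'/d$ for all
subvarieties $X'$ of codimension three. Applying this to $X\cdot G$ gives
$$
\kappa>\varphi(u)\,\frac{(\tau-1)u+k+(t-\tau)(u-2)}{\tau+M-2}.
$$
The ratio $((\tau-1)u+k)/(\tau+M-2)$ increases with $\tau$, and $\tau\geq2$.
Therefore
\begin{equation}\label{one}
\kappa M>\varphi(u)(u+k).
\end{equation}
If $m\geq2$, then $t>2.8$. The fraction is then at least $(1.8u+k-1.6)/M$ for
$\tau=2$, and at least $(2u+k)/(M+1)$ for $\tau\geq3$. Thus
\begin{equation}\label{two}
\kappa M>\varphi(u)\Big(\frac53u+k-1\Big)\qquad
\mbox{if } m\geq2,\ M\geq5,\ u\geq\frac92.
\end{equation}
We show that these inequalities cannot hold.

{\it Dimension four.} Take $\kappa=d$. With $w=u-1$, (\ref{one}) gives
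$$
d>w+k+3+\frac{2k+3}{w}+\frac{k+1}{w^2}>k+3+2\sqrt{2k+3}.
$$
This is false, because $d\leq5,9,12$ for $k=1,2,3$.

Now let $M\geq5$. If $d_k\geq3$, the bound (a) of Proposition 1.2 allows
$\kappa=12$. For the type $2^M$, $M\geq6$, the bounds (b), (c) and (R2) give
$\alpha\leq\frac38\Pi_3\mult_oX'$, which allows $\kappa=64/5$. In codimension
two, (b), (c) and (R2) give $\alpha\leq\eta\Pi_2\mult_oX$, and so
$\mult_oX\leq4m/(1-\eta)$, with $\eta$ as follows:
$$
\begin{array}{|l|c|c|}\hline
\mbox{type}&\eta&\kappa\\ \hline
d_k\geq3,\ 5\leq M\leq7,\ \Pi_2\geq36&1/6&12\\
d_k\geq3,\ M\geq8&2^{1-M/2}&12\\
2^7&1/6&64/5\\
2^M,\ M\geq8&3\cdot2^{-M/2}&64/5\\ \hline
\end{array}
$$
(For $d_k\geq3$ we have $\Pi_2\geq3\cdot2^{M-3}$. For $M=7$ we have
$\lambda(o)\leq8$.)

{\it The types in the table.} Here $\eta<1/5$, so $4m<\mult_oX<5m$, which
forces $m\geq2$. By (\ref{first}), $\eta>(2u-1)/u^2\geq2/(u+1)$, that is,
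$u>2/\eta-1$. Since $u\varphi(u)>4(u+2)$, inequality (\ref{two}) yields
$$
\kappa M>\frac{20}{3}\Big(\frac2\eta+1\Big)+4(k-1).
$$
In the first row the left side is at most 84 and the right side exceeds 86. In
the third row the left side is $89.6$ and the right side exceeds 110. For
$M=8$, in the second and fourth rows the left sides are 96 and $102.4$, while
the right sides exceed 113 and 105. The right sides grow faster with $M$. So
all these types are excluded.

{\it The remaining types} are $2^3\cdot3$, $2\cdot3^2$, $2^2\cdot4$ (with
$M=5$) and $2^4\cdot3$, $2^6$ (with $M=6$). We claim that
\begin{equation}\label{small}
\mult_oX\leq6m,\qquad\mbox{and}\quad\mult_oX\leq5\ \mbox{ if }m=1.
\end{equation}
For $M=6$ this holds because we can take $\eta=1/4$. For $M=5$ the first
inequality follows from (a). Let $M=5$, $m=1$, and note that $\Pi_2\geq12$. At
a point $y$ with curvilinear $\Delta_y$, (c) gives $\mult_yX\leq5$. By (R2)
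there are only finitely many other points, so $\mult_\ell X\leq5$ for every
line $\ell$. At those other points $\lambda(y)\leq4$, and (b) gives
$\mult_yX\leq4+20/12<6$. This proves (\ref{small}).

The function $\varphi(u)(u+c)$ increases when $u^2-3u\geq2c$. If $m=1$, then
$\varphi(u)<5$, so $u>5+2\sqrt5$, and (\ref{one}) gives
$\kappa M>5(5+2\sqrt5+k)$. If $m\geq2$, then $\varphi(u)<6$, so $u>3+\sqrt6$,
and (\ref{two}) gives $\kappa M>24+10\sqrt6+6k$. In both cases
$$
\kappa M>47.3+5k.
$$
But $\kappa M=60$ and $k\geq3$ for $M=5$; $\kappa M=72$ and $k=5$ for
$2^4\cdot3$; and $\kappa M=76.8$ and $k=6$ for $2^6$. Each case is a
contradiction.

{\bf 1.4. Four and five quadrics.} Keep $\codim B\geq4$, and let the type be
$2^4$ or $2^5$. By Proposition 1.1(ii) there is a component $X$ of $Z$ such
that the multiplicities of the curve $X\cdot Y$ at $o,o_1,o_2,o_3$ satisfy
\begin{equation}\label{alt}
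2\nu_0+\nu_1>16m\quad\mbox{or}\quad\nu_0+\nu_1+\nu_2+\nu_3>16m.
\end{equation}

We use three elementary remarks. First, by (R1) and Bertini's theorem, a
general hyperplane through $o$ cuts an irreducible subvariety of $V$ of
dimension at least two in a reduced irreducible cycle. Second, suppose that a
linear form $l$ cuts a variety in a reduced cycle on which a linear form $l'$
vanishes. Then $l'/l$ is regular on the normalization, hence constant. So such
a section has the same number of independent linear equations in $\{l=0\}$ as
the variety has in the ambient space. Third, it is one linear condition for
the virtual transform of a divisor to pass through the next point of a chain
of infinitely near points.

{\it The type $2^4$.} Here $Y\subset\PP^7$, and the irreducible curve
$X\cdot Y$ has degree $16m$. In the first case of (\ref{alt}), take the linear
forms that vanish doubly on $Y$ at $o$ and pass through $o_1$. In the second
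case, take those passing through $o,o_1,o_2,o_3$. Either space has dimension
at least three, and by (\ref{alt}) its members vanish on $X\cdot Y$. So $X$
lies in a $\PP^5$. It is a component of $V\cap\PP^5$, because a divisor on $V$
spans at least a hyperplane. As $V\cap\PP^5$ is cut out by quadrics,
$\deg X\leq8$. This contradicts $m\geq1$.

{\it The type $2^5$.} Write $Y=L\cap L'$, where $L,L'$ are general hyperplane
sections through $o$, and put $S=X\cdot L$. A superscript $+$ denotes the
strict transform under the blow up of $o$, with exceptional divisor $E$. The
tangent hyperplanes at $o$ give a subsystem of $|H-2E|$, whose base locus
consists of the transforms of the lines through $o$. This system is therefore
free on $L^+$. By (R2) and (c) we have $\nu_0\leq32m/5$, so
$$
(H-2E)^2\cdot S^+=32m-4\nu_0>0.
$$
Hence, for a general tangent hyperplane section $T$, the curve $C=S\cdot T$ is
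reduced and irreducible. It has degree $32m$ and multiplicity $2\nu_0$ at $o$,
and it lies in $Y'=L\cap T\subset\PP^8$.

We transfer the chain $o_1,o_2,o_3$ from $Y$ to $Y'$, ignoring the points with
$\nu_i=0$. Since $L'$ is general, $o_1$ is a general point of a curve
$P_1\subset S^+\cap E$. After $P_1$ is blown up, $o_2$ is a general point of a
curve $P_2$ which dominates $P_1$ and lies on the strict transform of $S$. In
the same way we get $P_3$. There are finitely many possible curves $P_i$, and
they depend only on $S$. A hypersurface transversal to $P_i$ at a general
point cuts the transform of $S$ in a curve whose multiplicity there is the
multiplicity of that surface along $P_i$. In particular the latter is $\nu_i$.
Now $T^+$ meets $P_1$ transversally in $2\deg P_1\geq2$ general points, over
which $P_2$ and $P_3$ are \'etale. So $Y'^+$ carries two disjoint chains, along
each of which $C^+$ has multiplicities $\nu_1,\nu_2,\nu_3$.

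In the first case of (\ref{alt}), take the four-dimensional space of tangent
linear forms on $\PP^8$, and impose passage through the first points of both
chains. In the second case, take the eight-dimensional space of linear forms
vanishing at $o$, and impose passage through both whole chains. At least two
independent forms remain. If one of them did not vanish on $C$, it would meet
$C$ with multiplicity at least $4\nu_0+2\nu_1$ or $2(\nu_0+\dots+\nu_3)$,
respectively, which exceeds $32m$. So they vanish on $C$, and $X$ lies in two
hyperplanes. Since $m\geq1$, $X$ is a linear section of $V$ and $m=1$. By
(R5), $\nu_i\leq\nu_0\leq4$, contrary to (\ref{alt}).

{\bf 1.5. Centres of codimension three.} We are left with $\codim B=3$. Fix
the divisors $G$ of Proposition 1.3, and let $Y$ be a general
three-dimensional linear section of $V$. At a point $y\in B\cap Y$, the
divisor $F$ induces a divisor over $Y$ with the same log discrepancy and the
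same orders of $\gb$ and $G$. Let $r$ be the order of $\gm_y$ along it, and
$v$ the scaled valuation. Then $u=A/r$ and $(A-1)/r\geq u-1\geq2$. So
$v(\gb)>n(u-1)$, and by Proposition 1.1(i) some component $X$ of $Z$ satisfies
$$
\nu:=\mult_BX\geq\mu_v(X\cdot Y)>4m.
$$
By Proposition 1.3, $\ord_FG>\tau(A-1)-A$. Both sides are integers, so
$\ord_FG\geq(\tau-1)(A-1)$ and $v(G)\geq2(\tau-1)$. Thus $B$ has coefficient
greater than $8m(\tau-1)$ in $X\cdot G$, and
\begin{equation}\label{degB}
8(\tau-1)\deg B<(\tau+M-2)d.
\end{equation}
In particular $\deg B<Md/8$. At a general point $o\in B$ we have
$\lambda(o)\leq3$ by (R2), so (\ref{hyp}) and (b) give
\begin{equation}\label{int}
\Pi_2(\nu-4m)\leq3\max_{\ell\ni o}\mult_\ell X\leq3\nu.
\end{equation}

Let $M\geq6$. Then $\deg B\geq d$, by the Lefschetz theorem or (R3). So
(\ref{degB}) gives $7\tau<M+6$, whence $M\geq9$. As $\nu-4m\geq1$,
(\ref{int}) gives
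$$
2^{M-2}-3\leq\Pi_2-3\leq12m\leq3t^2<3\Big(\frac{M+13}{7}\Big)^2,
$$
which is false for $M\geq9$.

Let $M=4$ or $5$. We claim that $B$ is covered by lines. Suppose not. By
(\ref{int}), a general point of $B$ lies on a line contained in $X$. These
lines are not in $B$, so they sweep out $X$. For $M=4$ we have $\deg B<8$, so
$\deg X\leq N_0$. Thus $m$ is an integer for $M=4$ too. Since $B$ is a
component of the singular locus of $X$, every line through a general $o\in B$
has $\mult_\ell X\leq1$. Now (\ref{int}) gives $4\leq\Pi_2\leq3$. This proves
the claim.

{\bf 1.6. Ruled surfaces on fivefolds.} Let $M=5$ and $b=\deg B<5d/8$. By
(R1), $B$ is not a plane. A surface other than a plane with two lines through
its general point is a quadric. So an irreducible family of lines sweeping out
$B$ has exactly one member through a general point. This family is therefore a
curve of degree $b$, birational to a general hyperplane section of $B$. Let
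that section have geometric genus $g$ and span $\PP^r$. By (R4),
$2g-2\geq d_kb$, and so $g>b$.

If $r=2$, then $b\geq d_k+3$, and $V$ contains the $\PP^3$ spanned by $B$.
This is impossible, so $r\geq3$. Castelnuovo's bound \cite[Chapter III]{ACGH},
$$
g\leq\sum_{i\geq1}\max\{0,\,b-1-i(r-1)\},
$$
now gives $b\geq3r-1\geq8$.

A hyperplane containing $B$ but not $X$ would give $\nu b\leq md$, so
$b<d/4\leq8$. Hence every hyperplane containing $B$ contains $X$. A hyperplane
is tangent to $V$ at only finitely many points, since on a curve there is no
non-zero map $\OO(-1)\to\bigoplus\OO(-d_i)$. So a linear section of
codimension two is singular in dimension at most one, and cannot be $X$. It
follows that $B$ lies in at most one hyperplane, that is, $r\geq k+3$. Then
$b\geq3k+8$. But $d\leq6,12,18,24,32$ for $k=1,\dots,5$, so $3k+8>5d/8$, a
contradiction.

{\bf 1.7. Lines on fourfolds.} Finally let $M=4$, so that $B=\ell$ is a line.
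By (R4), $N^*_{\ell/V}(1)$ is $\OO(1)^2\oplus\OO(2)$ or $\OO\oplus\OO(2)^2$.
It is generated by the linear forms vanishing on $\ell$. A general such form
has a nowhere vanishing component in $\OO(1)^2$, respectively in $\OO$. So a
general hyperplane section $L\supset\ell$ is smooth along $\ell$, and
$N^*_{\ell/L}(1)=\OO(2)^2$.

Blow up $\ell$ on $L$. The exceptional divisor is $Q\cong\PP^1\times\PP^1$,
with fibre class $f$ and horizontal ruling $s$. We have $H|_Q=f$ and
$-Q|_Q=s+f$, so $H^2Q=0$, $HQ^2=-1$, $Q^3=2$.

The system $\Sigma|_L$ is mobile. By inversion of adjunction,
$(L,\frac1n\Sigma|_L)$ is not log canonical at the generic point of $\ell$.
Let $\beta n$ be the multiplicity of $\Sigma|_L$ along $\ell$, so $\beta>1$.
Write the self-intersection of its strict transform as $Z_1+Z_Q$, where $Z_Q$
is the part supported on $Q$.

Corti's inequality \cite[Theorem 3.1]{Co} says the following. If $\Gamma$ is a
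smooth curve on a smooth surface, $\Lambda$ is a mobile system, $0\leq a\leq1$
and $(1-a)\Gamma+\frac1n\Lambda$ is not log canonical at a point, then
$\Lambda^2>4an^2$ at that point. For $\beta\leq2$ we apply it, with
$a=2-\beta$, on the transform of a general surface transversal to $\ell$. This
gives
$$
Z_Q\cdot f>4(2-\beta)n^2,
$$
which is trivially true for $\beta>2$ as well.

Suppose that $\theta>0$ and that $H-\theta Q$ is non-negative on all curves
not contained in $Q$. Since $(H-\theta Q)\cdot s=1+\theta$, we get
$$
d-(1+2\theta)\beta^2-2\theta\beta=(H-\beta Q)^2(H-\theta Q)
>4(1+\theta)(2-\beta).
$$
The value $\theta=1$ is always allowed. It gives
$d>3\beta^2-6\beta+16\geq13$, which leaves only the type $2^4$. For that type
we show that $\theta=3/2$ is allowed. This gives
$16>4\beta^2-7\beta+20$, which is false for every $\beta$.

Only finitely many lines on $V$ meet $\ell$. Otherwise they would contain an
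irreducible one-dimensional family, with normalization $C$. As
$\lambda(o)\leq3$ for general $o\in\ell$, the curve $C$ would map onto $\ell$
with degree at most two. But by (R4) the canonical map of $C$ is birational
onto its image, which is impossible for such a curve.

Write $\ell=\{z=0\}$, with coordinates $x_0,x_1$ on $\ell$, and
$f_i=x_0a_i(z)+x_1b_i(z)+c_i(z)$. On $V$ we have
$$
x_0(a_ib_j-a_jb_i)=b_ic_j-b_jc_i,\qquad x_1(a_ib_j-a_jb_i)=a_jc_i-a_ic_j.
$$
So the quadrics $a_ib_j-a_jb_i$ vanish to order at least three along $\ell$.
If they all vanish at $y\in V\setminus\ell$, the matrix
$(a_i(y),b_i(y),c_i(y))$ has rank at most one. Then the plane
$\langle\ell,y\rangle$ contains a line of $V$ through $y$. A general $L$ meets
the finitely many such lines only on $\ell$. Hence $|2H-3Q|$ has no base
points outside $Q$, as required.

All possible centres have been excluded. Q.E.D. for Theorem 3.

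\section*{\S2. The local inequality}

In this section we prove Proposition 1.1.

{\bf 2.1. Choice of coordinates.} Choose local coordinates with $v(x_1)=1$ and
with $a=\min(v(x_2),v(x_3))$ as large as possible. The maximum exists, because
$v$ is discrete and $u\geq1+2a$. Using these coordinates we may work on
$\CC^3$. Write $a=p/q$ in lowest terms, and assume that $v(x_2)=a$. If $q=1$,
we may also assume that $x_2/x_1^a$ has non-constant residue. Otherwise we
could increase $a$ by subtracting multiples of $x_1^a$ from $x_2$ and $x_3$.

{\bf Lemma 2.1.} {\it There are $\beta\geq0$ and $\gamma>0$, with
$1+a+\beta+\gamma=u$ and with $\beta=0$ if $q=1$, such that}
$$
\omega:=\liminf_{N\to\infty}\frac{6\dim\OO/\ga_N}{N^3}\geq
\frac{1}{(a+\beta/q)\gamma}.
$$

{\bf Proof.} Give $x_1,x_2,x_3$ the weights $1,a,0$. Put $\xi=x_2^q/x_1^p$,
and let $\zeta$ be a Laurent monomial in $x_1,x_2$ of weight $1/q$. Then
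$U=\mathop{\rm Spec}\CC[\zeta,\xi^{\pm1},x_3]$ is a chart of a weighted blow
up of the $x_3$-axis. Let $S=\{\zeta=0\}$. The divisor $K_U+S$ is the
pull-back of $K_{\CC^3}+\{x_1x_2=0\}$, so $v$ has log discrepancy $b=u-1-a>0$
with respect to $(U,S)$. The centre of $v$ on $U$ is either the curve
$\{x_3=0\}\subset S$, or a point $\xi=\xi_0$ of this curve. The second case
occurs only for $q\geq2$.

For rational $s>0$ let $\gc_s$ be the restriction to $S$ of the ideal
$\{v\geq s\}\subset\OO_U$. By inversion of adjunction, $\gc_s$ has log
canonical threshold at most $b/s$ at the generic point of the centre. We claim
that for some $\beta,\gamma\geq0$ with $\beta+\gamma=b$,
\begin{equation}\label{mon}
\mbox{the monomials }(\xi-\xi_0)^ix_3^j\mbox{ with }\beta i+\gamma j<s
\mbox{ are independent modulo }\gc_s.
\end{equation}
If the centre is the curve, then $\gc_s$ vanishes along it to order at least
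$s/b$. We take $\beta=0$, $\gamma=b$ and any $\xi_0$.

If the centre is a point, fix a monomial order in $\xi-\xi_0,x_3$, and let
$P_s$ be the Newton polygon of the initial ideal of $\gc_s$. Passing to the
initial ideal does not increase the threshold. A monomial ideal has threshold
greater than $c$ exactly when $(1/c,1/c)$ is interior to its Newton polygon
(see \cite[\S1]{dFEM} for both facts). So $(1/b,1/b)$ is not interior to any
$P_s/s$. These polygons form a directed family, since
$\gc_s^r\subset\gc_{rs}$. Their union is therefore convex, and $(1/b,1/b)$ is
not interior to it. A separating line gives $\beta,\gamma\geq0$ with
$\beta+\gamma=b$ and $\beta i+\gamma j\geq s$ on $P_s$. This proves
(\ref{mon}).

Let $w\in\frac1q{\mathbb Z}$, $w\geq0$. The map
$g\mapsto(g/\zeta^{qw})|_S$ identifies the homogeneous polynomials of weight
$w$, up to a power of $\xi$, with the span of the $(\xi-\xi_0)^ix_3^j$ for
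$0\leq i\leq n_w$ and $j\geq0$, where $n_w=w/p+O(1)$. If $g\in\ga_N$ has
lowest weight $w<N$, then $(g/\zeta^{qw})|_S\in\gc_{N-w}$. By (\ref{mon}), the
polynomials corresponding to the triples
$$
(w,i,j),\qquad0\leq i\leq n_w,\quad j\geq0,\quad w+\beta i+\gamma j<N,
$$
are therefore independent modulo $\ga_N$. Since $\ga_N$ has finite colength,
$\gamma>0$. The number of triples is $qN^3/(6(p+\beta)\gamma)+O(N^2)$. Q.E.D.

{\bf 2.2. Proof of Proposition 1.1.} An ideal $I$ of finite colength has
$I^r\subset\ga_{rv(I)}$, so $e(I)\geq v(I)^3\omega$. Take the equations of
$D_1,D_2$ and a general $g\in\ga_N$, raise them to powers having the same
value under $v$, and apply this to the ideal they generate. We get
$e(\ga_N,C)\geq\rho^2N\omega$. Thus $\mu_v(C)\geq\rho^2\omega$. Since
$(a+\beta/q)\gamma\leq(u-1)^2/4$, part (i) follows.

Now let $\rho>nu$. As $u^2\geq4(1+a+\beta)\gamma$, we obtain
$$
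\mu_v(C)>4n^2\,\frac{1+a+\beta}{a+\beta/q}\geq4n^2\,\frac{1+a}{a}.
$$
The last step holds because either $\beta=0$ or $q\geq2\geq(1+a)/a$. Take the
germ $\{x_2=x_3=0\}$. By (\ref{mu}),
$$
\nu_0+\dots+\nu_{r-1}=e((x_1^r,x_2,x_3),C)\geq\min(r,a)\,\mu_v(C).
$$
If $1\leq a\leq3$, then $(1+\min(2,a))(1+a)/a\geq4$, and the first inequality
of (ii) holds. If $a\geq3$, then $\min(4,a)(1+a)/a\geq4$, and the second one
holds. Q.E.D.

\section*{\S3. Hypertangent divisors and lines}

In this section we prove Proposition 1.2. Intersection multiplicities are as
in \cite{Ful}. We write $e(I,R)$ for the Samuel multiplicity of an ideal $I$
on a variety $R$, extended to cycles by linearity.

{\bf 3.1. Two estimates for multiplicities.}

{\bf Lemma 3.1.} {\it Let $I$ be an ideal of finite colength at a smooth point
$p$, and $R$ a subvariety through $p$. Then $e(I,R)\leq e(I)\mult_pR$.}

{\bf Proof.} Work with germs in $(\CC^n,0)$. Let $W$ be a general linear
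subspace of dimension complementary to $R$. The addition map
$\psi\colon R\times W\to\CC^n$ is finite of degree $\mult_0R$. Since
$\psi^*I+\gm_W=I|_R+\gm_W$, we have
$$
e(I)\mult_0R=e(\psi^*I)\geq e(\psi^*I+\gm_W)=e(I,R).
$$
Q.E.D.

{\bf Lemma 3.2.} {\it Let $\Delta$ be a linearly independent curvilinear
subscheme of a projective space, with local ideals $I_p$. For an effective
cycle $R$ of dimension $r$ we have $\sum_pe(I_p,R)\leq(r+1)\deg R$.}

{\bf Proof.} Adding reduced points, we may assume that $\Delta$ spans the
space. The linear forms are then identified with the algebra
$\OO_\Delta=\prod\CC[x]/(x^{l_i})$. Its group of units is connected and
commutative, and acts on the projective space preserving $\Delta$. The dual
module of $\OO_\Delta$ is isomorphic to $\OO_\Delta$, so there are finitely
many orbits, and their closures are linear.

The sum in question is invariant under this group and upper semicontinuous on
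the Chow variety. By Borel's fixed point theorem we may assume that $R$ is
invariant, and hence a sum of linear spaces. For a linear space $R$ the sum is
the length of $\Delta\cap R$, which is at most $r+1$. Q.E.D.

{\bf 3.2. Proof of Proposition 1.2.} If $p_s=q_{i,j}|_E$, put
$h_s=(q_{i,1}+\dots+q_{i,j-1})|_V$. This polynomial has degree at most
$\delta_s-1$ and lies in $\gm_o^{\delta_s}$, with term $-p_s$ of order
$\delta_s$. The common zeros of all the $h_s$ in the affine chart form the
lines on $V$ through $o$. By B\'ezout's theorem, an irreducible curve
$\Gamma\ni o$ which is not a line therefore satisfies
\begin{equation}\label{curve}
(\delta_M-1)\deg\Gamma\geq\delta_M\mult_o\Gamma.
\end{equation}

For $s=c+1,\dots,M-1$ let $D_s\in|(\delta_s-1)H|$ be given by
$\sum_{i\leq s}g_ih_i=0$, where the $g_i$ are general forms of degree
$\delta_s-\delta_i$ in the affine coordinates. For the type $2^M$ we extend
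the sum over all $i\leq M$. Let $R$ be the projectivized tangent cone of $X$
at $o$, a cycle of degree $\mult_oX$ on $E$. By (R1), the tangent cones of the
$D_s$ successively cut $R$ properly. Intersect $X$ with
$D_{c+1},\dots,D_{M-1}$, discarding at each step the components that miss $o$.
The result is a 1-cycle $C$ with
$$
\mult_oC=\frac{\Pi_c}{\delta_M}\mult_oX,\qquad
\deg C\leq\deg X\prod_{s=c+1}^{M-1}(\delta_s-1).
$$
Let $\alpha$ be the sum of the coefficients of the lines in $C$. Then (a) is
clear. By (\ref{curve}), $(\delta_M-1)\deg C\geq\delta_M\mult_oC-\alpha$. This
gives (\ref{hyp}), because $\prod_{s=1}^M\delta_s/(\delta_s-1)=d$ and each
factor is at most 2.

Let $\ell\subset V$ be a line through $o$, with direction $p$. Let $S$ be a
general slice transversal to $\ell$ at a general point. Let $I$ be the ideal
at that point of $S$ generated by $h_1,\dots,h_{M-1}$, or by all the $h_i$ for
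the type $2^M$. Then
$$
e(I)\leq e(I_p).
$$
Indeed, take $h_1,\dots,h_{M-1}$, or $M-1$ general linear combinations of the
$h_i$ for the type $2^M$. Near $p$, the strict transforms of these divisors
meet in a 1-cycle whose intersection number with $E$ at $p$ is $e(I_p)$. The
coefficient of $\ell^+$ in this cycle is at least $e(I)$.

Next, the equations of the $D_s$ generate a reduction of $I$ on $X\cap S$, and
their leading forms generate a reduction of $I_p$ on $R$. For the type $2^M$
this is clear, since they are general combinations of the generators. For the
other types, the fibre cone of the ideal has dimension $M-1-c$ and lies in
$\CC^{M-1}$, with coordinates $y_i$ corresponding to the generators. The
divisor $D_s$ gives a general linear form in $y_1,\dots,y_s$. After the
preceding cuts the cone has dimension $M-s$, whereas $\{y_1=\dots=y_s=0\}$ has
dimension $M-1-s$. So these forms are a system of parameters on the cone, as
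needed.

Thus the coefficient of $\ell$ in $C$ is at most $e(I,X\cdot S)$, and also at
most $(C^+\cdot E)_p=e(I_p,R)$. The first bound and Lemma 3.1 give (b). The
second bound, (R2) and Lemma 3.2 give (c).

For part (ii), let $R_0$ be a component of $R$. On $E$ the projection is given
by $(p_1:\dots:p_k)$. As $k\geq3$, it is defined at the generic point of
$R_0$, and it is enough to show that the image of $R_0$ has dimension at least
$k-3$. If $k<M$, this holds because by (R1) the fibres have codimension $k-1$
in $E$. If $k=M\geq5$, then $M-3$ general combinations of the $p_i$ cut $R_0$
in $2^{M-3}\deg R_0$ points, counted with multiplicity. By (R2) and the two
lemmas, $\sum e(I_p,R_0)<2^{M-3}\deg R_0$. So some of these points lie outside
$\Delta_o$, and the image has dimension $M-3$. Q.E.D.

\section*{\S4. Proof of Theorem 2}

{\bf 4.1. Tuples of forms.} Let ${\cal T}_N$ be the space of tuples
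$p=(p_1,\dots,p_{N+1})$ of forms on $\PP^N$ of fixed degrees
$2\leq\delta_1\leq\dots\leq\delta_{N+1}$. If the scheme $\{p_1=\dots=p_N=0\}$
is finite, let $\Delta'(p)$ be the union of its connected components supported
on $\{p_{N+1}=0\}$, and let $\lambda'(p)$ be the length of $\Delta'(p)$.
Otherwise put $\lambda'(p)=\infty$. The function $\lambda'$ is upper
semicontinuous.

The next lemma is the first estimate of \cite[Proposition 1]{P14}. We include
the proof, since we need it for all degrees and dimensions.

{\bf Lemma 4.1.} {\it Tuples of $N$ forms of degrees at least two on $\PP^N$
with infinitely many common zeros have codimension at least $N+2$.}

{\bf Proof.} Suppose that the forms vanish on an irreducible curve spanning a
subspace $P\cong\PP^r$. Let $e_s$ be the largest dimension of a component of
$P\cap\{p_1=\dots=p_s=0\}$ that spans $P$. Then $e_0=r$ and $e_N\geq1$, so
$e_s=e_{s-1}$ for at least $N-r+1$ values of $s$. For each of them, $p_s$
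vanishes on one of finitely many varieties spanning $P$, determined by the
earlier forms. This imposes at least $2r+1$ conditions. Hence the codimension
is at least
$$
(N-r+1)(2r+1)-(r+1)(N-r)=r(N-r)+2r+1\geq N+2.
$$
Q.E.D.

{\bf Lemma 4.2.} {\it The tuples for which $\Delta'$ contains a linearly
independent curvilinear scheme of length $l$ have codimension at least $l$.
Those for which it contains a linearly dependent curvilinear scheme have
codimension at least $N+2$.}

{\bf Proof.} A minimal dependent scheme has length $l=r+2$ and spans some
$\PP^r$. Like an independent scheme, it imposes independent conditions on
forms of degree at least two. If a scheme of either kind has $j$ points, its
inclusion in $\Delta'$ therefore imposes $Nl+j$ conditions. Curvilinear
schemes of length $l$ with $j$ points in $\PP^r$ depend on $(r-1)l+j$
parameters. Taking $r=N$ gives the first claim. For the second, the
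codimension is at least $(N-r+1)(r+2)-(r+1)(N-r)=N+2$. Q.E.D.

{\bf 4.2. The inductive estimate.}

{\bf Proposition 4.1.} {\it Let $p$ be a general member of an irreducible
subvariety ${\cal X}\subset{\cal T}_N$ of codimension at most $a\leq N+1$. If
$\Delta'(p)$ is curvilinear, then $\lambda'(p)\leq a$. Otherwise $a\geq5$ and
$\lambda'(p)\leq3\cdot2^{a/2-2}$.}

{\bf Proof.} By Lemma 4.1, any $N$ of the forms $p_i$ have finitely many
common zeros. The curvilinear case follows from Lemma 4.2. In the other case
we use induction on $N$, for all sequences of degrees at once. Put
$\mu=\lambda'(p)$. Enlarging ${\cal X}$, we may assume that it is invariant
under changes of coordinates and under scaling of each form.

{\it The standard form.} Let $O=(1:0:\dots:0)$, and let ${\cal T}^0_N$ be the
space of tuples vanishing at $O$. Consider the members of ${\cal X}$ for which
$O$ is a non-curvilinear point of $\Delta'$. Choose a component ${\cal X}^0$
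of this set whose translates are dense in ${\cal X}$. It has codimension at
most $a-1$ in ${\cal T}^0_N$, and it is invariant under scalings and under the
stabilizer of $O$.

For a general member of ${\cal X}^0$, let $r_i$ be the rank of the
differentials $dp_1,\dots,dp_{i-1}$ at $O$. Let $J$ be the set of $i\leq N$
for which $dp_i$ depends on them. Then $b=\sharp J\geq2$, and $N-r_i\geq b$
for $i\in J$. From each $p_i$, $i\in J$, subtract the combination of the
earlier forms $p_j$, $j\notin J$, multiplied by powers of $x_0$, which makes
it singular at $O$. This does not change $\lambda'$. The closure ${\cal Y}$ of
the set of resulting tuples has codimension
\begin{equation}\label{ex}
c\leq a-1-\sum_{i\in J}(N-r_i)\leq a-1-b^2
\end{equation}
in the subspace of ${\cal T}^0_N$ where the $p_i$, $i\in J$, are singular at
$O$. In particular $a\geq5$ and $c<N$. This also starts the induction, since
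it forces $N\geq4$.

{\it Restriction to a hyperplane.} Fix $s\in J$, and let $p'$ be the tuple
with $p_s$ omitted. For a general member of ${\cal Y}$, the common zeros of
$p'$ are those of the corresponding forms before the subtraction. So they are
finite in number, and by invariance none of them lies on $\{x_0=0\}$.

The fibres of the map $p\mapsto p'$ on ${\cal Y}$ are cones, and the linear
forms $h$ vanishing at $O$ form a space of dimension $N>c$. Hence the pairs
$(p',h)$, with $p'$ general as above and $h\neq0$, for which
$p_s=h^2x_0^{\delta_s-2}$ gives a member of ${\cal Y}$, contain a family of
codimension at most $c$. For such a pair,
$$
\mu\leq\lambda'(p)=2\lambda'(p'|_{\{h=0\}}).
$$
The factor $x_0$ contributes nothing. It is non-zero at the points counted,
and a curve of zeros of $p_1,\dots,p_N$ in $\{x_0=0\}$ would contain a common
zero of $p'$.

Fix a general $h$ occurring in this family, and restrict the tuples $p'$ to
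$\{h=0\}\cong\PP^{N-1}$. Restriction is linear and surjective, so the
codimension remains at most $c$. Let $r'_i\geq r_i-1$ be the new ranks. To each
$p_i$, $i\in J\setminus\{s\}$, add arbitrary combinations of $r_i'$ earlier
forms with independent differentials. Then let the point $O$ vary; each tuple
has only finitely many common zeros. We obtain an irreducible family in
${\cal T}_{N-1}$ on which $\lambda'\geq\mu/2$. By (\ref{ex}) its codimension is
$$
a'\leq1+c+\sum_{i\in J\setminus\{s\}}(N-1-r'_i)\leq
a-b-\sum_{i\in J\setminus\{s\}}(1+r'_i-r_i).
$$
Thus $a'\leq a-2$. If the $dp_j$, $j\notin J$, $j\leq N$, remain independent
on $\{h=0\}$, then $r'_i=r_i$ and $a'\leq a-3$. If they do not, the new scheme
has a tangent space of dimension $b\geq2$. By induction,
$$
\mu\leq2\max\{a-3,\ 3\cdot2^{(a-2)/2-2}\}=3\cdot2^{a/2-2},
$$
where the equality holds for all integers $a\geq5$. Q.E.D.

{\bf 4.3. The conditions (R1), (R2) and (R5).} Put $N=M-1$. Once $o$ and the
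linear parts $q_{i,1}$ are fixed, the remaining coefficients of the $f_i$ map
linearly onto ${\cal T}_N$. So a condition of codimension $a$ in ${\cal T}_N$
holds, on a general $V$, along a set of codimension at least $a$. That set is
empty if $a>M$. We have $\Delta_o\subset\Delta'$ and $\lambda(o)\leq\lambda'$,
with equalities unless the type is $2^M$. So Lemmas 4.1, 4.2 and Proposition
4.1 give (R1) and (R2), apart from the two special assertions about quadrics.

For the type $2^M$, a non-curvilinear $\Delta_o$ contains the first
infinitesimal neighbourhood $\Xi$ of a point in a plane. These schemes form an
irreducible family of dimension $3M-7$, and each imposes $3M$ conditions. So
the locus of such tuples is irreducible of codimension at least 7. For $M=7$,
the ideal sheaf of $\Xi\subset\PP^6$ is generated by quadrics and has seven
local generators. Hence seven general quadrics through $\Xi$ define exactly
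$\Xi$, and $e(I_p)=4$. The other tuples of this locus have codimension at
least 8. This completes the proof of (R2).

For (R5), let the section $\{l_1=l_2=0\}$ be singular at $o$. We may assume
that $l_1$ is tangent to $V$ at $o$. Suppose first that $l_2$ is tangent too.
The quadratic terms of $l_1|_V$ and $l_2|_V$ cannot vanish on a common divisor
in $E$. Otherwise the three remaining quadrics would cut on it a subscheme of
$\Delta_o$ of length at least 8, contrary to (R2). So the multiplicity is 4.

If $l_2$ is not tangent, choose affine coordinates with $l_1=y_1$, $l_2=x_5$,
in which $V$ is given by
$$
y_i=q_i(x)+\sum_jy_jl_{ij}(x)+c_i(y),\qquad i=1,\dots,5.
$$
Multiplicity at least 4 means that $q_1$ and $\sum_{j\geq2}q_jl_{1j}$ vanish on
$\{x_5=0\}$. The first requirement imposes 10 conditions. The second holds
either when all four forms $l_{1j}$ vanish there, which is 16 conditions, or
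under at least 10 linear conditions on $q_2,\dots,q_5$. The flag
$\langle l_1\rangle\subset\langle l_1,l_2\rangle$ depends on $4+8$ parameters.
So the codimension is at least $20-12>5$, and this case does not occur on a
general $V$.

{\bf 4.4. The conditions (R3) and (R4).} Both concern subvarieties of bounded
degree, so they fail on constructible sets of tuples. It suffices to show that
these sets are not dense.

By the Noether--Lefschetz theorem \cite{De}, on a very general complete
intersection of even dimension $M\geq4$, other than a quadric or an
intersection of two quadrics, every algebraic class of codimension $M/2$ is a
rational multiple of $H^{M/2}$. The class $H^{M/2}$ is indivisible in integral
cohomology by the Lefschetz theorem. This gives (R3).

Let ${\cal F}$ be the variety of pairs $(\ell,(f_i))$ with $f_i|_\ell=0$ for
all $i$. It is the total space of the vector bundle ${\cal K}$ on the
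Grassmannian with fibre $\bigoplus H^0(I_\ell(d_i))$, so it is smooth. By
generic smoothness, on a general $V$ every line has $H^1(N_{\ell/V})=0$. The
variety of lines $\Phi$ is then smooth of dimension $M-2$, and by adjunction
$K_\Phi=(\sum\binom{d_i}{2}-1)\sigma$.

The bundle ${\cal K}$ is a quotient of a sum of copies of the bundle with
fibre $H^0(I_\ell(1))$. The latter is dual to the universal quotient bundle,
so its twist by $\sigma$ is globally generated. The tangent bundle
$T_{\cal F}$ is generated by ${\cal K}$ and the vector fields of the linear
group. Hence $T_{\cal F}(\sigma)$ is globally generated.

Suppose that a general $V$ has a curve $C$ violating (R4). After an \'etale
base change, such curves form a smooth family over the space of tuples,
mapping to ${\cal F}$. The normal sheaf of $C\to\Phi$, of rank $M-3$, is the
restriction of the normal sheaf of this family. So it is a quotient of
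$T_{\cal F}|_C$, and its twist by $\sigma$ has effective first Chern class.
That class is
$$
K_C-K_\Phi+(M-3)\sigma=K_C-\Big(2+\sum_i\binom{d_i-1}{2}\Big)\sigma.
$$
Since $2+\binom{d_k-1}{2}\geq d_k$, the class $K_C-d_k\sigma$ is effective, a
contradiction. This proves (R4). Q.E.D. for Theorem 2, and so for Theorem 1.

\begin{thebibliography}{99}\small

\bibitem{AS} Angehrn U. and Siu Y.-T., Effective freeness and point separation
for adjoint bundles, Invent. Math. {\bf 122} (1995), 291--308.

\bibitem{ACGH} Arbarello E., Cornalba M., Griffiths P. and Harris J., Geometry
of Algebraic Curves, Vol.~I, Springer, 1985.

\bibitem{Ch} Cheltsov I.A., Non-rationality of the 4-dimensional smooth
complete intersection of a quadric and a quartic not containing planes, Sb.
Math. {\bf 194} (2003), 1679--1699.

\bibitem{Co} Corti A., Singularities of linear systems and 3-fold birational
geometry, in: Explicit Birational Geometry of 3-folds, LMS Lecture Note Ser.
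{\bf 281} (2000), 259--312.

\bibitem{De} Deligne P., Le th\'eor\`eme de Noether, SGA 7 II, Expos\'e XIX,
Lecture Notes in Math. {\bf 340}, Springer, 1973.

\bibitem{Ein} Ein L., Subvarieties of generic complete intersections, Invent.
Math. {\bf 94} (1988), 163--169.

\bibitem{EP} Evans D. and Pukhlikov A.V., Birationally rigid complete
intersections of high codimension, Izv. Math. {\bf 83} (2019);
arXiv:1803.02305.

\bibitem{dF} de Fernex T., Birationally rigid hypersurfaces, Invent. Math.
{\bf 192} (2013), 533--566; erratum, {\bf 203} (2016), 675--680.

\bibitem{dFEM} de Fernex T., Ein L. and Musta\c t\u a M., Multiplicities and
log canonical threshold, J. Algebraic Geom. {\bf 13} (2004), 603--615.

\bibitem{Ful} Fulton W., Intersection Theory, Springer, 1984.

\bibitem{IM} Iskovskikh V.A. and Manin Yu.I., Three-dimensional quartics and
counterexamples to the L\"uroth problem, Mat. Sb. {\bf 86} (1971), 140--166.

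\bibitem{Ko} Koll\'ar J. et al., Flips and Abundance for Algebraic Threefolds,
Ast\'erisque {\bf 211} (1992).

\bibitem{Laz} Lazarsfeld R., Positivity in Algebraic Geometry II, Springer,
2004.

\bibitem{P98} Pukhlikov A.V., Birational automorphisms of Fano hypersurfaces,
Invent. Math. {\bf 134} (1998), 401--426.

\bibitem{P01} Pukhlikov A.V., Birationally rigid Fano complete intersections,
J. Reine Angew. Math. {\bf 541} (2001), 55--79.

\bibitem{P13} Pukhlikov A.V., Birationally rigid complete intersections of
quadrics and cubics, Izv. Math. {\bf 77} (2013), No.~4; arXiv:1205.1998.

\bibitem{Book} Pukhlikov A.V., Birationally Rigid Varieties, Math. Surveys and
Monographs {\bf 190}, AMS, 2013.

\bibitem{P14} Pukhlikov A.V., Birationally rigid Fano complete intersections.
II, J. Reine Angew. Math. {\bf 688} (2014), 209--218.

\bibitem{Su} Suzuki F., Birational rigidity of complete intersections, Math.
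Z. {\bf 285} (2017), 479--492.

\bibitem{Vo} Voisin C., On a conjecture of Clemens on rational curves on
hypersurfaces, J. Differential Geom. {\bf 44} (1996), 200--213.

\bibitem{Zh} Zhuang Z., Birational superrigidity and K-stability of Fano
complete intersections of index one (with an appendix written jointly with
C.~Stibitz), Duke Math. J. {\bf 169} (2020); arXiv:1802.08389.

\end{thebibliography}

\end{document}
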